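\documentclass[10pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{question}{Question}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\dist}{dist}
\newcommand{\per}{\mathrm{Per}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\numberwithin{equation}{section}

\begin{document}

\title[Almost every measure preserving homeomorphism is Bernoulli]{Almost every measure preserving homeomorphism is Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}
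\subjclass[2020]{37A05, 37A25, 37A35, 37C20, 37E05, 28C10}
\keywords{Lebesgue measure preserving, Haar null set, prevalence, Bernoulli shift, exponential mixing, periodic points, standard map}

\begin{abstract}
We show that almost every volume preserving homeomorphism of a closed connected manifold of dimension at least two, in the sense of Haar null sets, is isomorphic to the Bernoulli shift of infinite entropy. The same holds for Hamiltonian homeomorphisms and for automorphisms of a Lebesgue space. Thus a single conjugacy class contains almost every measure preserving transformation. For the proof we construct one random homeomorphism, close to the identity, whose composition with any given measure preserving homeomorphism is almost surely Bernoulli and exponentially mixing. On a Riemannian manifold the periodic points of each large period of this composition have full Hausdorff dimension. We obtain the analogous result for Lebesgue measure preserving interval maps. Finally, we show that for every $\alpha<1$ almost every standard map of class $C^\alpha$ is exponentially mixing.
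\end{abstract}
\maketitle

\section{Introduction}

A property of elements of a Polish group $G$ can be typical in two senses. It is \emph{generic} if it holds on a dense $G_\delta$ set, and it holds for \emph{almost every} element if it holds off a Haar null set. Here a Borel set $A\subset G$ is \emph{Haar null} if some Borel probability measure on $G$ vanishes on all the translates $f_1Af_2$, $f_1,f_2\in G$. This notion goes back to Christensen \cite{Ch}, see the survey \cite{EN}. In a locally compact group it gives the null sets of Haar measure, and in a Banach space it is the basis of the prevalence of Hunt, Sauer and Yorke \cite{HSY}.

For conservative systems the first sense is well understood. In 1941 Oxtoby and Ulam \cite{OU} gave the ergodic hypothesis a rigorous form by proving that the generic volume preserving homeomorphism is ergodic. The generic automorphism of a Lebesgue space is weakly mixing by Halmos \cite{Ha}, but it is not mixing by Rokhlin \cite{Ro}, and its entropy is zero. Katok and Stepin \cite{KS} found the same behavior for homeomorphisms, and Alpern proved that all generic ergodic properties pass from automorphisms to homeomorphisms, see \cite{AP}. Every conjugacy class of automorphisms is meager, and Foreman and Weiss \cite{FW} showed that no generic set of automorphisms can be classified by countable structures.

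Let $I:=[0,1]$ and let $C_\lambda(I)$ be the space of continuous maps of $I$ which preserve the Lebesgue measure $\lambda$. Bobok, \v Cin\v c, Oprocha and Troubetzkoy developed a parallel theory for this space. Its generic element
\begin{enumerate}[(a)]
\item is weakly mixing and not mixing \cite{BT},
\item has zero metric entropy \cite{BCOT2},
\item has a set of periodic points of Hausdorff dimension zero \cite{BCOT},
\item has the shadowing property \cite{BCOT}.
\end{enumerate}
A generic set may be Haar null, so none of these results says what happens with probability one.

\begin{question}\label{q1}
Is almost every conservative system ergodic? If so, which ergodic systems occur?
\end{question}

Conjugacy classes have been studied from this point of view by Dougherty and Mycielski \cite{DM} for permutations of the integers, and by Darji, Elekes, Kalina, Kiss and Vidny\'anszky \cite{DEKKV} for homeomorphisms of the interval and the circle and for the unitary group. We know of no earlier answer to Question~\ref{q1}. Bernoulli diffeomorphisms exist on every closed connected smooth manifold of dimension at least two \cite{BFK}, but Bernoulli homeomorphisms form a meager set.

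Throughout, $M$ is a closed connected topological manifold of dimension $d\ge2$ with a fixed metric, and $\lambda$ also denotes a non-atomic Borel probability measure on $M$ with full support. Let $H_\lambda(M)$ be the group of homeomorphisms preserving $\lambda$, with the uniform topology. Let $\Aut(I,\lambda)$ be the group of invertible measure preserving transformations of $I$, with the weak topology. Our main result answers Question~\ref{q1} for these groups.

\begin{thm}\label{t:main}
Let $G$ be one of the following groups:
\begin{enumerate}
\item $H_\lambda(M)$,
\item $\Aut(I,\lambda)$,
\item the closure in $H_\lambda(M)$ of the group of Hamiltonian diffeomorphisms, where $M$ is symplectic and $\lambda$ is the normalized Liouville measure.
\end{enumerate}
Then almost every element of $G$ is isomorphic to the Bernoulli shift of infinite entropy.
\end{thm}

In particular, almost every system is mixing of all orders, and off a Haar null set any two systems are isomorphic. The Bernoulli property says nothing about the geometry of a map, and in view of (a) and (c) one may ask for more.

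\begin{question}
How fast does a randomly chosen conservative map mix, and how large is its set of periodic points?
\end{question}

We call $g$ \emph{exponentially mixing} if for every $\beta\in(0,1]$ there are $C>0$ and $\theta<1$ such that
$$\Big|\int u\cdot(v\circ g^t)\,d\lambda-\int u\,d\lambda\int v\,d\lambda\Big|\le C\theta^t\|u\|_{C^\beta}\|v\|_{C^\beta}$$
for all $t\ge0$ and all $\beta$-H\"older functions $u,v$. We write $\per(g,k)$ for the set of points of least period $k$. Theorem~\ref{t:main} is a consequence of the following statement, in which the law of the perturbation does not depend on the map being perturbed.

\begin{thm}\label{t:probe}
For every $\eps>0$ there is a random element $X$ of $H_\lambda(M)$, taking values in a compact set of homeomorphisms $\eps$-close to the identity, with the following property. For every Borel map $f\colon M\to M$ preserving $\lambda$, the map $g=X\circ f$ almost surely satisfies:
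\begin{enumerate}
\item\label{i:mix} $g$ is exponentially mixing.
\item\label{i:ber} The natural extension of $g$ is isomorphic to the Bernoulli shift of infinite entropy.
\item\label{i:per} If $f$ is continuous, $M$ is Riemannian and $\lambda$ is its normalized volume, then for every nonempty open set $O$ and all large $k$ the set $\per(g,k)\cap O$ has Hausdorff dimension $d$.
\end{enumerate}
\end{thm}

Properties \eqref{i:mix} and \eqref{i:per} are not invariant under conjugacy, so we assert them only for the one-sided translates $X\circ f$. In the same sense, (a), (b) and (c) are reversed for interval maps.

\begin{thm}\label{t:interval}
For every $\eps>0$ there is a random element $X$ of $C_\lambda(I)$, taking values in a compact set of maps $\eps$-close to the identity, such that for every $f\in C_\lambda(I)$ the map $g=X\circ f$ almost surely satisfies the three conclusions of Theorem~\ref{t:probe} with $d=1$.
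\end{thm}

The homeomorphism $X$ of Theorem~\ref{t:probe} has a very poor modulus of continuity. Some roughness is necessary, since KAM theory gives open sets of smooth area preserving maps which are not ergodic.

\begin{question}
How regular can the maps be if almost all of them are to mix exponentially fast?
\end{question}

Let $\T:=\R/\Z$. For the standard family we reach every H\"older exponent below one.

\begin{thm}\label{t:standard}
Let $0<\alpha<1$. For a prevalent set of $V\in C^\alpha(\T,\R)$ the homeomorphism
$$(x,y)\mapsto\big(x+y+V(x),\,y+V(x)\big)$$
of $\T^2$ is exponentially mixing with respect to the Lebesgue measure.
\end{thm}

Our perturbations are compositions of shears. Exponential mixing is known for smooth random shears which are chosen afresh at every time step \cite{BCG}, and for certain fixed Lipschitz shears of large amplitude \cite{ELM}. Here the shears are small, they are chosen only once, and $f$ is arbitrary, so there is neither independence in time nor hyperbolicity to start from. The idea that a fixed rough function can act like noise is due to Catellier and Gubinelli \cite{CG}, and the prevalence of such functions was proved by Galeati and Gubinelli \cite{GG}.

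To iterate such a perturbation we reveal its randomness one scale at a time. Averaging over the scales not yet revealed turns $g$ into a mixing Markov chain. We show that revealing one more scale changes this chain very little, provided that $X$ is composed of two independent halves. The ergodic properties of the chains then survive the passage to the deterministic limit.

The paper is organized as follows. In Section~\ref{s:prelim} we construct $X$ and the Markov chains and prove the main estimate, Lemma~\ref{l:replace}. Sections~\ref{s:mix}, \ref{s:ber} and \ref{s:per} prove the three parts of Theorem~\ref{t:probe}. We deduce Theorem~\ref{t:main} at the end of Section~\ref{s:ber} and Theorem~\ref{t:interval} in Subsection~\ref{ss:interval}. Section~\ref{s:standard}, which is independent of the others, proves Theorem~\ref{t:standard}. We leave open whether Theorem~\ref{t:main} holds on manifolds with boundary, and whether almost every conservative map has the shadowing property.

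\section{Preliminaries}\label{s:prelim}

Let $L^2_0$ be the space of functions in $L^2(\lambda)$ with mean zero, and let $\|\cdot\|_0$ be the operator norm on $L^2_0$. A \emph{Markov operator} is a positive operator $K$ on $L^2(\lambda)$ with $K1=K^*1=1$. An example is $U_fu:=u\circ f$ for a measure preserving map $f$. Both $K$ and $K^*$ preserve $L^2_0$ and are contractions of every $L^p$. If $K$ has an integral kernel with respect to $\lambda$, we denote it by $K(x,y)$. Having a kernel bounded by $b$ is equivalent to $\|K\|_{L^1\to L^\infty}\le b$. Hence a product of Markov operators has a kernel bounded by $b$ as soon as one of its factors does. The Hilbert--Schmidt norm $\|\cdot\|_{\HS}$ is the $L^2$ norm of the kernel. It dominates the operator norm and the $L^1$ norm of the kernel. The letters $C$ and $c$ denote positive constants which may change from line to line.

For stationary processes $Y,Y'$ with the same finite alphabet $\cQ$, Ornstein's distance $\bar d(Y,Y')$ is the least value of $\mathbb P(Y_0\ne Y'_0)$ over stationary couplings. It is also the limit, as $L\to\infty$, of the least expected proportion of disagreements over couplings of the blocks of length $L$. It is lower semicontinuous under convergence of finite-dimensional distributions, and the entropies satisfy
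\begin{equation}\label{e:fano}
|h(Y)-h(Y')|\le\bar d(Y,Y')\log\#\cQ+\log2 .
\end{equation}
A process or an automorphism is called \emph{Bernoulli} if it is isomorphic to a Bernoulli shift. We use the following theorems of Ornstein and of Friedman and Ornstein, see \cite{Or,Sh}.
\begin{enumerate}[(O1)]
\item If the total variation distance between the law of $(Y_t)_{t>\ell}$ and its conditional law given $(Y_t)_{t\le0}$ tends to zero uniformly as $\ell\to\infty$, then $Y$ is Bernoulli.
\item A $\bar d$-limit of Bernoulli processes is Bernoulli.
\item An automorphism generated by an increasing sequence of Bernoulli factors is Bernoulli. A nontrivial factor of a Bernoulli automorphism is Bernoulli. All Bernoulli shifts of infinite entropy are isomorphic.
\end{enumerate}

\subsection{Random twist perturbations}\label{ss:twist}
By the homeomorphic measures theorem \cite{OU}, a finite non-atomic measure on a cube which has full support and vanishes on the boundary is a homeomorphic image of a multiple of the Lebesgue measure. So we can choose finitely many charts of $M$ with range $(-4,4)^d$, in each of which $\lambda$ is a constant multiple of the Lebesgue measure, and whose \emph{cores} $(-1,1)^d$ cover $M$.

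Let $\chi_0$ be a smooth function which equals $1$ on $[-2,2]$, vanishes for $|s|\ge3$, and is positive and real analytic for $2<|s|<3$. Put $\chi(x):=\prod_l\chi_0(x_l)$. For each chart and each $i\in\{1,\dots,d\}$ choose $i'\ne i$ and put $H:=\chi(x)x_{i'}$, extended by zero to $M$. Consider the flow of the vector field
$$(\partial_{i'}H)\,\partial_i-(\partial_iH)\,\partial_{i'}.$$
It preserves $\lambda$ and $H$, it is trivial outside $(-3,3)^d$, and its generator equals $\partial_i$ on $[-2,2]^d$. If $M$ is symplectic, we use Darboux charts, take for $x_{i'}$ the coordinate conjugate to $x_i$, and use instead the Hamiltonian flow of a suitable constant multiple of $H$. It has the same three properties.

The function $s\chi_0(s)$ is countable-to-one on $(-3,3)$, so the level sets of $H$ in $(-3,3)^d$ are null. We compose $H$ with its distribution function on $(-3,3)^d$ and keep the name $H$. Finally we list the flows chart by chart, and within a chart in the order $i=1,\dots,d$. This gives measure preserving flows $\Phi_1,\dots,\Phi_m$, open sets $O_j$ and continuous functions $H_j\colon M\to[0,1]$. The flow $\Phi_j$ preserves $H_j$ and is trivial outside $O_j$, and $H_j$ is uniformly distributed with respect to the normalized restriction of $\lambda$ to $O_j$.

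\begin{definition}
The \emph{twist} along $\Phi_j$ with a continuous \emph{profile} $\varphi\colon[0,1]\to\R$ is the map $x\mapsto\Phi_j^{\varphi(H_j(x))}(x)$.
\end{definition}

A twist is a homeomorphism, its inverse being the twist with profile $-\varphi$. It preserves $\lambda$: this is clear when $\varphi$ is a step function, and it passes to uniform limits. In the symplectic case a twist is a uniform limit of time-one maps of Hamiltonians which are smooth functions of $\chi(x)x_{i'}$.

Fix $a\in(0,1]$ so small that the following holds. If we run $\Phi_1,\dots,\Phi_m$ one after another, each for a time in $[-a,a]$, then every point moves by less than $\eps/2$, and a point which starts in the core of a chart stays in the cube $(-2,2)^d$ of that chart throughout. Put $a_n:=2^{-n}a$. Let $\tau(s):=4\dist(s,\Z)-1$ be the periodic tent function with range $[-1,1]$, and let $N_n\ge1$ be numbers to be chosen later. For $1\le j\le m$ and $n\ge1$ take independent random variables $\omega_{j,n}$ and $\xi_{j,n}$, uniformly distributed on $[0,1]$ and $[0,N_n]$ respectively. We call them the variables of \emph{level} $n$. Put
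$$\varphi_{j,n}(h):=\sum_{i=1}^{n}a_i\,\tau(\xi_{j,i}h+\omega_{j,i}),\qquad \varphi_j:=\lim_{n\to\infty}\varphi_{j,n}.$$
Let $S_j$ be the twist along $\Phi_j$ with profile $\varphi_j$, and let
$$Z:=S_m\circ\dots\circ S_1 .$$
The homeomorphism $Z$ depends continuously on the random variables, which range over a compact product of intervals.

For $n\ge0$ let $K_n$ be the conditional expectation of $U_Z$ given the variables of levels at most $n$. For each fixed $h$ the variable $\tau(\xi_{j,i}h+\omega_{j,i})$ is uniform on $[-1,1]$, and different twists are independent. Therefore $K_n=K_{n,1}\cdots K_{n,m}$, where
\begin{equation}\label{e:Knj}
K_{n,j}u(x)=\int u\big(\Phi_j^{\varphi_{j,n}(H_j(x))+t}(x)\big)\,d\nu_n(t)
\end{equation}
and $\nu_n$ is the convolution of the uniform distributions on $[-a_i,a_i]$, $i>n$. All these operators are Markov operators.

\begin{lem}\label{l:three}
There are constants $C_0,c_0>0$, independent of the sequence $(N_n)$ and of the random variables, such that:
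\begin{enumerate}
\item\label{k:kernel} $K_n$ has a kernel bounded by $b_n:=C_02^{dn}$,
\item\label{k:gap} $\|K_n\|_0\le1-c_04^{-n}$,
\item\label{k:var} for $n\ge1$ and all bounded real functions $u,v$,
$$\big(\E\,\langle u,(K_n-K_{n-1})v\rangle^2\big)^{1/2}\le4mN_n^{-1/4}\|u\|_\infty\|v\|_\infty .$$
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1. The kernel.} Start from a point $x$ and perform the $m$ random moves described by \eqref{e:Knj}. Choose a chart whose core contains $x$. Among the $d$ consecutive moves belonging to this chart, the $i$-th changes only the $i$-th coordinate. Given the earlier moves, the new value of this coordinate has a density bounded by that of $\nu_n$, hence by $1/(2a_{n+1})$. So after these $d$ moves the law of the point is at most $C_02^{dn}\lambda$. The remaining moves preserve $\lambda$, and hence this bound.

\textbf{Step 2. The gap.} Write $u\circ\Phi_j^t=e^{itD_j}u$ with $D_j$ self-adjoint, and put $Q_j:=\min(1,|D_j|)$. The group $e^{itD_j}$ commutes with multiplication by $H_j$. In the joint functional calculus $K_{n,j}=\kappa(H_j,D_j)$, where
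$$\kappa(h,s)=\int e^{i(\varphi_{j,n}(h)+t)s}\,d\nu_n(t).$$
Since $|\varphi_{j,n}(h)+t|\le1$, we have $|1-\kappa(h,s)|\le2\min(1,|s|)$. Since $|\kappa(h,s)|\le|\sin(a_{n+1}s)/(a_{n+1}s)|$, we have $1-|\kappa(h,s)|^2\ge c\,4^{-n}\min(1,s^2)$. Hence
\begin{equation}\label{e:Q}
\|u-K_{n,j}u\|_2\le2\|Q_ju\|_2,\qquad c\,4^{-n}\|Q_ju\|_2^2\le\|u\|_2^2-\|K_{n,j}u\|_2^2 .
\end{equation}

We claim that $\sum_j\|Q_ju\|_2$ is bounded away from zero on the unit sphere of $L^2_0$. Otherwise there are unit vectors $u_i\in L^2_0$ with $Q_ju_i\to0$ for every $j$, and then $u_i-K_0u_i\to0$ by \eqref{e:Q}. The operator $K_0$ is compact by Step~1. So a subsequence of $(u_i)$ converges to a unit vector $u\in L^2_0$ which is invariant under all the flows. Such a function is almost everywhere constant on each core, and hence on the connected manifold $M$. This contradiction proves the claim.

Now let $u\in L^2_0$ be a unit vector and put $\eta:=(1-\|K_nu\|_2^2)^{1/2}$. Let $v_m:=u$ and $v_{j-1}:=K_{n,j}v_j$. By \eqref{e:Q}, both $\|Q_jv_j\|_2$ and $\|v_j-v_{j-1}\|_2$ are at most $C2^n\eta$. Therefore $\|Q_ju\|_2\le C2^n\eta$ for every $j$. The claim gives $\eta\ge c2^{-n}$, which proves \eqref{k:gap}.

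\textbf{Step 3. The variance.} Assume that $\|u\|_\infty,\|v\|_\infty\le1$. Changing the factors of $K_n$ one at a time, we write $\langle u,(K_n-K_{n-1})v\rangle$ as a sum of $m$ terms $\langle u',(K_{n,j}-K_{n-1,j})v'\rangle$. Here $u',v'$ are bounded by $1$ and do not depend on $(\xi,\omega):=(\xi_{j,n},\omega_{j,n})$. Fix all the other variables. By \eqref{e:Knj} the term has the form
$$\int_{O_j}F\big(x,\xi H_j(x)+\omega\big)\,d\lambda(x),$$
where $|F|\le2$ and $F(x,\cdot)$ is $1$-periodic with mean zero. For $x,x'\in O_j$ put $h=H_j(x)$ and $h'=H_j(x')$. The function $s\mapsto\int_0^1F(x,\omega)F(x',\omega+s)\,d\omega$ is $1$-periodic, has mean zero and is bounded by $4$. Averaging it over $s=\xi(h'-h)$ gives
$$\big|\E\,F(x,\xi h+\omega)F(x',\xi h'+\omega)\big|\le4\min\Big(1,\frac1{N_n|h-h'|}\Big)\le\frac{4}{\sqrt{N_n|h-h'|}}.$$
Since $H_j$ is uniformly distributed and $\int_0^1\!\int_0^1|h-h'|^{-1/2}\,dh\,dh'=8/3$, the second moment of the term is at most $16N_n^{-1/2}$. Summing the $m$ terms proves \eqref{k:var}.
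\end{proof}

\subsection{The approximating Markov chains}
Fix Borel partitions $\cR_n$ of $M$ into $4^{dn}$ sets of equal measure. Fix finite Borel partitions $\cP_n$ such that $\cP_n$ refines $\cR_n$ and $\cP_{n-1}$ and has atoms of diameter at most $r_n:=2^{-n^2}$. Let $E_n$ be the conditional expectation with respect to $\cP_n$. Let $b'_n\ge b_n$ be a bound for the kernel of $E_n$, and put $\delta_n:=2^{-n^3}$. None of these objects depends on the sequence $(N_n)$, so we may now choose $N_n$ so large that
\begin{equation}\label{e:N}
4m\,(\#\cP_n)^2\,(b'_n)^2\,N_n^{-1/4}\le2^{-n}\delta_n .
\end{equation}

\begin{definition}
The random homeomorphism of Theorem~\ref{t:probe} is $X:=Z''\circ Z'$, where $Z'$ and $Z''$ are independent copies of $Z$.
\end{definition}

Let $K'_n,K''_n$ be the operators associated with $Z',Z''$. Fix a measure preserving Borel map $f$, let $g=X\circ f$, and put
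$$A_n:=U_fK'_n,\qquad B_n:=K''_n,\qquad T_n:=A_nB_n .$$
The sequences $(A_n)$ and $(B_n)$ are independent. Each of them satisfies the three conclusions of Lemma~\ref{l:three}; for the third we use that $U_f^*$ is a contraction of $L^\infty$. Consequently $T_n$ satisfies the first two.

The measure $T_n(x,y)\,d\lambda(y)$ is the law of $\widetilde X(f(x))$, where $\widetilde X$ is obtained from $X$ by resampling the variables of levels greater than $n$. So it is carried by a ball around $g(x)$ whose radius tends to zero, uniformly in $x$. In particular $T_nu\to u\circ g$ uniformly for continuous $u$, and hence
\begin{equation}\label{e:strong}
T_n\to U_g\quad\text{strongly on }L^2(\lambda).
\end{equation}

The difference $A_n-A_{n-1}$ is not small in norm. The next lemma says that it becomes small when placed between two operators from the other half. We write $1_P$ for multiplication by the indicator function of $P$.

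\begin{lem}\label{l:replace}
Almost surely, for all large $n$ we have
\begin{equation}\label{e:replace}
\sum_{P,P'\in\cP_n}\|R\,1_P\,\Delta\,1_{P'}R'\|_{\HS}\le\delta_n
\end{equation}
whenever $\Delta=A_n-A_{n-1}$ and $R,R'\in\{B_{n-1},B_n,E_n\}$, or $\Delta=B_n-B_{n-1}$ and $R,R'\in\{A_{n-1},A_n,E_n\}$.
\end{lem}

\begin{proof}
The pair $(R,R')$ is independent of $\Delta$, and both kernels are bounded by $b'_n$. The kernel of $R1_P\Delta1_{P'}R'$ at $(x,y)$ is
$$\big\langle1_PR(x,\cdot),\,\Delta\big(1_{P'}R'(\cdot,y)\big)\big\rangle .$$
We condition on $(R,R')$, apply Lemma~\ref{l:three}\eqref{k:var} and integrate over $(x,y)$. This gives $\E\|R1_P\Delta1_{P'}R'\|_{\HS}\le4m(b'_n)^2N_n^{-1/4}$. By \eqref{e:N} and Markov's inequality, each of the $18$ instances of \eqref{e:replace} fails with probability at most $2^{-n}$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

In the proof of Theorem~\ref{t:probe} we fix values of the random variables for which the conclusion of Lemma~\ref{l:replace} holds. No further exceptional set will be removed.

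\section{Exponential mixing for randomly perturbed measure preserving maps}\label{s:mix}

The gap given by Lemma~\ref{l:three} tends to zero with $n$. We first show that the chains nevertheless mix at a common rate.

\begin{lem}\label{l:rate}
There are $\sigma\in(1,2]$ and $n_0$ such that
$$\Gamma_n:=\sum_{t\ge0}\sigma^t\|T_n^t\|_0\le8^n\qquad\text{for all }n\ge n_0 .$$
\end{lem}

\begin{proof}
Choose $n_0$ such that for $n\ge n_0$ the estimate \eqref{e:replace} holds, $48\cdot8^n\delta_n\le1$ and $2\cdot4^n/c_0\le8^n$. Put $\gamma:=c_04^{-n_0}$ and $\sigma:=1+\gamma/2$. Then $\sigma\|T_{n_0}\|_0\le1-\gamma/2$, so $\Gamma_{n_0}\le2/\gamma\le8^{n_0}$.

Let $n>n_0$ and assume that $\Gamma_{n-1}\le8^{n-1}$. Write $S=T_n$, $T=T_{n-1}$ and
$$D:=S-T=(A_n-A_{n-1})B_n+A_{n-1}(B_n-B_{n-1}).$$
Both $S$ and $T$ begin with a factor $A_i$ and end with a factor $B_i$. So \eqref{e:replace} gives
\begin{equation}\label{e:sandwich}
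\|RDR'\|_0\le2\delta_n\qquad\text{for }R,R'\in\{S,T,E_n\}.
\end{equation}
For $t\ge2$ we have
$$S^t=ST^{t-2}S+\sum_{i+j=t-3}(ST^i)\,D\,S^{j+1}.$$
Apply \eqref{e:sandwich} to $D$ and its two neighbors in each summand. With $i_-:=\max(i-1,0)$ we obtain
$$\|S^t\|_0\le\|T^{t-2}\|_0+2\delta_n\sum_{i+j=t-3}\|T^{i_-}\|_0\,\|S^j\|_0 .$$
Note that $\Gamma_{n-1}\ge1$ and $\sum_i\sigma^i\|T^{i_-}\|_0=1+\sigma\Gamma_{n-1}\le3\Gamma_{n-1}$. Hence every partial sum $\Gamma$ of the series defining $\Gamma_n$ satisfies
$$\Gamma\le1+\sigma+\sigma^2\Gamma_{n-1}+6\sigma^3\delta_n\Gamma_{n-1}\Gamma\le7\Gamma_{n-1}+\tfrac18\Gamma .$$
Thus $\Gamma_n\le8\Gamma_{n-1}$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:probe}\eqref{i:mix}]
Let $u,v$ have mean zero and $C^\beta$ norm at most $1$. Let $n>n_0$ and keep the notation $S,T,D$. We have
$$E_n(S^t-T^t)E_n=\sum_{i+j=t-1}E_nT^iDS^jE_n ,$$
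so by \eqref{e:sandwich} and Lemma~\ref{l:rate}
$$\|E_n(S^t-T^t)E_n\|_0\le2\delta_n\sum_{i+j=t-1}\|T^{i_-}\|_0\,\|S^{j_-}\|_0\le36\cdot64^n\delta_n\sigma^{-t}.$$
The functions $u,v$ differ from $E_nu,E_nv$ by at most $r_n^\beta$. Therefore
$$|\langle u,T_n^tv\rangle-\langle u,T_{n-1}^tv\rangle|\le\big(36\cdot64^n\delta_n+4\cdot8^nr_n^\beta\big)\sigma^{-t}.$$
The expression in brackets is summable in $n$, and $|\langle u,T_{n_0}^tv\rangle|\le8^{n_0}\sigma^{-t}$. By \eqref{e:strong} we conclude that $|\langle u,v\circ g^t\rangle|\le C\sigma^{-t}$, with $C$ independent of $u$, $v$ and $t$.
\end{proof}

\section{The Bernoulli property holds for almost every measure preserving transformation}\label{s:ber}

Let $(x^n_t)_{t\in\Z}$ be the stationary Markov chain with transition operator $T_n$ and marginal $\lambda$. For a finite partition $\cQ$ let $Y^n(\cQ)$ be the process which records the atom of $\cQ$ containing $x^n_t$. Let $Y^\infty(\cQ)$ be the process defined by $\cQ$ and the natural extension of $g$. By \eqref{e:strong}, the finite-dimensional distributions of $Y^n(\cQ)$ converge to those of $Y^\infty(\cQ)$. We upgrade this to convergence in $\bar d$.

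\begin{lem}\label{l:dbar}
Every process $Y^n(\cQ)$ with $n<\infty$ is Bernoulli. There is a constant $C$ such that for all large $n$ and every partition $\cQ$ coarser than $\cP_n$,
$$\bar d\big(Y^n(\cQ),Y^\infty(\cQ)\big)\le Cn^22^{-n}.$$
\end{lem}

\begin{proof}
\textbf{Step 1. Loss of memory.} Given $(x^n_t)_{t\le0}$, the point $x^n_1$ has a density bounded by $b_n$. So the density of $x^n_{\ell+1}$ is within $b_n\|T_n^\ell\|_0$ of $1$ in $L^2$. By the Markov property, the law of $(x^n_t)_{t>\ell}$ and its conditional law given $(x^n_t)_{t\le0}$ are within
\begin{equation}\label{e:memory}
b_n\|T_n^\ell\|_0
\end{equation}
in total variation. Since $\|T_n\|_0<1$, the first assertion follows from (O1).

\textbf{Step 2. Comparison of blocks.} We claim that for large $n$ and every $L$ the laws of the blocks of length $L+1$ of $Y^n(\cP_n)$ and $Y^{n-1}(\cP_n)$ are within $2L\delta_n$ in $\ell^1$.

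Let $W_0,\dots,W_{2L+1}$ be operators with $W_i\in\{A_{n-1},A_n\}$ for odd $i$ and $W_i\in\{B_{n-1},B_n\}$ for even $i$. They define a probability distribution on sequences of atoms of $\cP_n$ by
$$(P_0,\dots,P_{2L})\mapsto\big\langle1,\,W_01_{P_0}W_11_{P_1}\cdots W_{2L}1_{P_{2L}}W_{2L+1}1\big\rangle .$$
This distribution does not depend on $W_0$ and $W_{2L+1}$. Change the level of one operator $W_i$, $1\le i\le2L$, and let $\Delta$ be the difference of its two values. The probability of $(P_0,\dots,P_{2L})$ changes by
$$\big\langle u,\,W_{i-1}1_{P_{i-1}}\Delta1_{P_i}W_{i+1}u'\big\rangle .$$
Here $u\ge0$ depends only on $P_0,\dots,P_{i-2}$, and $u'\ge0$ depends only on $P_{i+1},\dots,P_{2L}$. Since all the operators are Markov, the sum of the functions $u$ over these atoms is the constant $1$, and so is the sum of the functions $u'$. Hence the $\ell^1$ norm of the change is at most the sum over $P_{i-1},P_i$ of the $L^1$ norms of the kernels of $W_{i-1}1_{P_{i-1}}\Delta1_{P_i}W_{i+1}$. By \eqref{e:replace} this is at most $\delta_n$. We change $W_1,\dots,W_{2L}$ one at a time and then forget the atoms with odd indices. This proves the claim.

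\textbf{Step 3. Coupling.} Let $\ell=n^2$ and $L=2^n$. Take any past of $Y^n(\cP_n)$ and any past of $Y^{n-1}(\cP_n)$ up to time $0$. By \eqref{e:memory}, Lemma~\ref{l:rate} and Step~2, the two conditional laws of the symbols at times $\ell+1,\dots,L$ are within
$$\eta_n:=2b_n8^n\sigma^{-n^2}+2^{n+1}\delta_n$$
in total variation. So we can couple the two processes successively on blocks of length $L$, in such a way that in each block the last $L-\ell$ symbols agree with probability at least $1-\eta_n$. For large $n$ this gives
$$\bar d\big(Y^n(\cP_n),Y^{n-1}(\cP_n)\big)\le\ell/L+\eta_n\le2n^22^{-n}.$$
The same bound holds for every coarser partition. We sum these bounds over the levels greater than $n$ and use the lower semicontinuity of $\bar d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:probe}\eqref{i:ber}]
By Lemma~\ref{l:dbar} and (O2), the process $Y^\infty(\cP_k)$ is Bernoulli for every $k$. These processes define an increasing sequence of factors which generates the natural extension of $g$. By (O3) the natural extension is Bernoulli, and it remains to show that its entropy is infinite.

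Given the past, each symbol of $Y^n(\cR_n)$ has probability at most $b_n4^{-dn}=C_02^{-dn}$. So $h(Y^n(\cR_n))\ge dn\log2-\log C_0$. By \eqref{e:fano} and Lemma~\ref{l:dbar}, the difference between the entropies of $Y^n(\cR_n)$ and $Y^\infty(\cR_n)$ is bounded. Therefore
\begin{equation}\label{e:entropy}
h_\lambda(g,\cR_n)\to\infty .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We identify $\Aut(I,\lambda)$ with $\Aut(M,\lambda)$ by an isomorphism of measure spaces. In each of the three cases $G$ embeds continuously in $\Aut(M,\lambda)$, and the law of $X$ is a Borel probability measure on $G$. Let $A$ be the set of elements of $G$ which are not isomorphic to the Bernoulli shift of infinite entropy. It is a Borel set, because the orbits of a continuous action of a Polish group, and in particular the conjugacy classes of $\Aut(M,\lambda)$, are Borel \cite[Theorem 15.14]{Ke}.

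Let $f_1,f_2\in G$. The element $f_1^{-1}Xf_2^{-1}$ is conjugate to $X\circ(f_2^{-1}f_1^{-1})$. By Theorem~\ref{t:probe}\eqref{i:ber} it almost surely lies outside $A$. Thus the law of $X$ vanishes on $f_1Af_2$, and $A$ is Haar null.
\end{proof}

\section{Dimension of periodic points for randomly perturbed measure preserving maps}\label{s:per}

We obtain a measure on the periodic orbits of $g$ as a limit of measures on closed paths of the Markov chains.

\begin{proof}[Proof of Theorem~\ref{t:probe}\eqref{i:per}]
\textbf{Step 1. Closed paths.} For $k\ge2$ let $\Lambda_n$ be the measure on $M^k$ with density
$$T_n(x_0,x_1)\,T_n(x_1,x_2)\cdots T_n(x_{k-1},x_0).$$
The marginal of $x_0$ has a density bounded by $b_n$. For $0<j<k$ the marginal of $(x_0,x_j)$ has a density bounded by $b_n^2$.

Call a product of $k$ atoms of $\cP_n$ an \emph{$n$-box}. We compare the masses of the $n$-boxes under $\Lambda_n$ and $\Lambda_{n-1}$ as in Step~2 of Lemma~\ref{l:dbar}, now for a cyclic word of $2k$ operators. When one operator is changed, it and its two neighbors are estimated by \eqref{e:replace}. The other $2k-3\ge1$ operators contribute nonnegative kernels whose sum over the remaining atoms is at most $b_n$. So the two families of masses are within $2kb_n\delta_n$ in $\ell^1$. For large $n$ we have $2\sum_{i>n}b_i\delta_i\le\delta_n$. Hence there is $n_1\ge n_0$, independent of $k$, such that
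\begin{equation}\label{e:loops}
|\Lambda_{n'}(F)-\Lambda_n(F)|\le k\delta_n
\end{equation}
whenever $n'\ge n\ge n_1$ and $F$ is a union of $n$-boxes.

In particular the total masses are bounded. Let $\Lambda$ be a weak limit point of $(\Lambda_n)$ and let $\mu$ be its first marginal. Recall that $T_n(x,\cdot)$ is carried by a ball around $g(x)$ whose radius tends to zero. As $g$ is continuous, $\Lambda$ is carried by the tuples $(x,g(x),\dots,g^{k-1}(x))$ with $g^k(x)=x$.

\textbf{Step 2. Upper bounds.} If $F$ is the union of the $n$-boxes which meet an open set $W\subset M^k$, then $\Lambda(W)\le\Lambda_n(F)+k\delta_n$ by \eqref{e:loops}. For $W=\{\dist(x_0,x_j)<r_n\}$, $0<j<k$, this gives
$$\Lambda\{x_0=x_j\}\le Cb_n^2r_n^d+k\delta_n\to0 .$$
So $\mu$ is carried by $\per(g,k)$. For a ball $B$ of small radius $r$, where $r_n\le r<r_{n-1}$, it gives
$$\mu(B)\le Cb_nr^d+k\delta_n\le C(k)\,2^{dn}r^d .$$
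Since $r<2^{-(n-1)^2}$, the factor $2^{dn}$ is $r^{-o(1)}$ as $r\to0$. By the mass distribution principle, every Borel set of positive $\mu$-measure has Hausdorff dimension $d$.

\textbf{Step 3. Lower bound.} Choose an atom $P$ of some $\cP_i$ with $\lambda(P)>0$ and $\overline P\subset O$. The first marginal of $\Lambda_n$ has the density
$$1+\big\langle T_n(x,\cdot)-1,\;T_n^{k-2}\big(T_n(\cdot,x)-1\big)\big\rangle\ge1-b_n8^n\sigma^{2-k}.$$
Take $k$ large and $n=\lfloor\sqrt k\rfloor$. By \eqref{e:loops},
$$\mu(\overline P)\ge\lambda(P)\big(1-b_n8^n\sigma^{2-k}\big)-k\delta_n ,$$
and the right-hand side tends to $\lambda(P)$ as $k\to\infty$. So $\mu(\per(g,k)\cap O)>0$ for all large $k$, and Step~2 finishes the proof.
\end{proof}

\subsection{Lebesgue measure preserving interval maps}\label{ss:interval}
There are no twists on the interval. However, Theorem~\ref{t:probe} allows $f$ to be non-invertible, so we can pass through the sphere.

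\begin{proof}[Proof of Theorem~\ref{t:interval}]
Let $M$ be the round two-sphere and let $\pi\colon M\to I$ be the height function, rescaled to have range $I$. By Archimedes' theorem $\pi$ is measure preserving, and so is the continuous map $I^2\to M$ given by height and longitude. Hilbert's curve is a continuous measure preserving map $I\to I^2$ which runs from $(0,0)$ to $(1,0)$. We concatenate rescaled copies of it, mapping $[j/J,(j+1)/J]$ onto $[j/J,(j+1)/J]\times I$ for $0\le j<J$, and then map $I^2$ to $M$. This gives a continuous measure preserving map $p\colon I\to M$ such that $\pi\circ p$ is $1/J$-close to the identity.

Let $X_M$ be the random homeomorphism of Theorem~\ref{t:probe}, constructed with the partitions $\cR_n$ which are the preimages under $\pi$ of partitions of $I$ into equal intervals. Put $X:=\pi\circ X_M\circ p\in C_\lambda(I)$. It is $\eps$-close to the identity if $J$ is large and $X_M$ is close enough to the identity. For $f\in C_\lambda(I)$ put
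$$g:=X\circ f,\qquad\widetilde g:=X_M\circ(p\circ f\circ\pi).$$
Then $\pi\circ\widetilde g=g\circ\pi$, and Theorem~\ref{t:probe} applies to $\widetilde g$.

Exponential mixing passes to $g$ because $\pi$ is Lipschitz. The natural extension of $g$ is Bernoulli by (O3), and its entropy is infinite by \eqref{e:entropy} and the choice of $\cR_n$. Since $\widetilde g(x)$ depends only on $\pi(x)$, the map $\pi$ is injective on the periodic points of $\widetilde g$. So it maps $\per(\widetilde g,k)\cap\pi^{-1}(O)$ into $\per(g,k)\cap O$. Away from the poles $\pi$ is locally a coordinate projection, so it lowers Hausdorff dimension by at most one. Hence $\per(g,k)\cap O$ has dimension one for all large $k$.
\end{proof}

\section{Exponential mixing is prevalent for H\"older standard maps}\label{s:standard}

Put $e(s):=e^{2\pi is}$ and $\psi(y):=2y+V(y)$. The linear change of variables $(x,y)\mapsto(x-y,x)$ turns the map of Theorem~\ref{t:standard} into
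$$g(x,y)=(y,\psi(y)-x).$$
Let $M_l$ be multiplication by $e(l\psi)$ on $L^2(\T)$. For a function $u$ of one variable,
\begin{equation}\label{e:blocks}
U_g\big(u(x)e(ly)\big)=e(-lx)\,(M_lu)(y).
\end{equation}
Fix $\alpha'\in(\alpha,1)$, then $q>1$ with $\alpha'q^2<1$, and then $\gamma>0$ smaller than $1-\alpha'q^2$ and $(q^2-q)/2$. Let $\Pi_l$ be the orthogonal projection of $L^2(\T)$ onto the frequencies of modulus at most $|l|^q$. The following lemma is a variant of the prevalence of irregular functions proved in \cite{GG}; we include a short proof.

\begin{lem}\label{l:irregular}
For a prevalent set of $V\in C^\alpha(\T,\R)$,
\begin{equation}\label{e:irregular}
\|\Pi_lM_l\Pi_l\|\le|l|^{-\gamma}\qquad\text{for all large }|l|.
\end{equation}
\end{lem}

\begin{proof}
For $n\ge1$ and each dyadic arc $J$ of length $2^{-n}$ put $\theta_J:=\max(0,1-2^n\dist(\cdot,J))$, and let the $\zeta_J$ be independent and uniform on $[-1,1]$. The random series
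$$v:=\sum_{n\ge1}2^{-\alpha'n}\sum_{|J|=2^{-n}}\zeta_J\theta_J$$
takes values in a compact subset of $C^\alpha$. Since \eqref{e:irregular} is a Borel condition, it suffices to verify it almost surely for $V=V_0+v$, where $V_0$ is arbitrary.

Let $N=|l|^q$. Using a smooth cutoff in frequency, choose a function $W$ on $\T$ whose Fourier coefficients equal $1$ on $[-2N,2N]$, with $\|W\|_1\le C$ and $\|W\|_\infty,\|W'\|_1\le CN$. The operator $\Pi_lM_l\Pi_l$ does not change if $e(l\psi)$ is replaced by $F:=W*e(l\psi)$. So its norm is at most $\|F\|_\infty$.

Choose $n$ with $2^n\le|l|^{q^2}<2^{n+1}$ and write $F(y)=\sum_J\int_JW(y-x)e(l\psi(x))\,dx$, summing over the dyadic arcs of length $2^{-n}$. Consider every second arc, and fix all random variables except the $\zeta_J$ of these arcs. The corresponding terms are then independent. Each is $e(l2^{-\alpha'n}\zeta_J)$ times a constant of modulus at most $w_J:=\int_J|W(y-x)|\,dx$. The mean of their sum is therefore $O(2^{\alpha'n}/|l|)=O(|l|^{\alpha'q^2-1})$, and $\sum_Jw_J^2\le CN2^{-n}\le C|l|^{q-q^2}$. The other arcs are treated in the same way. For large $|l|$, Hoeffding's inequality gives
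$$\mathbb P\big(|F(y)|>\tfrac12|l|^{-\gamma}\big)\le C\exp\big(-c|l|^{q^2-q-2\gamma}\big).$$
As $\|F'\|_\infty\le CN$ and $\gamma<1$, it is enough to control $F$ at $\lceil|l|^{q+1}\rceil$ equally spaced points. The Borel--Cantelli lemma gives \eqref{e:irregular}.
\end{proof}

We now use an anisotropic Sobolev space, a tool borrowed from hyperbolic dynamics \cite{BaTs,FR}.

\begin{proof}[Proof of Theorem~\ref{t:standard}]
Assume \eqref{e:irregular}. Given $\beta$, fix $0<s<\min(\beta,\gamma/2)$.

\textbf{Step 1. Compactness.} For $(k,l)\in\Z^2\setminus\{0\}$ put $w(k,l):=|k|^s$ if $|k|\ge|l|$, and $w(k,l):=|l|^{-s}$ otherwise. Let $\cH$ be the Hilbert space of distributions on $\T^2$ with mean zero and
$$\|u\|_\cH^2:=\sum w(k,l)^2|\hat u(k,l)|^2<\infty .$$
For distributions with mean zero we have the continuous inclusions $C^\beta\subset H^s\subset\cH\subset H^{-s}$, where $H^{\pm s}$ are the Sobolev spaces.

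By \eqref{e:blocks}, $U_g$ is the orthogonal sum of the operators $M_l$, each acting from the weights $w(\cdot,l)$ to the weights $w(-l,\cdot)$. Each summand is compact, because the first weights tend to infinity and the second are bounded. Let $l\ne0$. The first weights are at least $|l|^{-s}$, and at least $|l|^{qs}$ at frequencies beyond $|l|^q$. The second are at most $|l|^s$, and at most $|l|^{-qs}$ at frequencies beyond $|l|^q$. Writing
$$M_l=\Pi_lM_l\Pi_l+M_l(1-\Pi_l)+(1-\Pi_l)M_l\Pi_l ,$$
we see that for large $|l|$ the summand has norm at most $|l|^{2s-\gamma}+2|l|^{s-qs}$. This tends to zero, so $U_g$ is compact on $\cH$. It remains to show that it has no eigenvalue of modulus at least $1$ on $\cH$.

\textbf{Step 2. Reduction to eigenfunctions in $H^s$.} For trigonometric polynomials $u,v$ with mean zero, the function $\langle(z-U_g)^{-1}v,u\rangle$, computed in $\cH$, is meromorphic for $z\ne0$. For large $|z|$, and hence for all $|z|>1$, it agrees with the same function computed in $L^2_0$, where $U_g$ is unitary. Such polynomials are dense in $\cH$ and in its dual. So the resolvent on $\cH$ has no poles with $|z|>1$. At a point $z$ of the unit circle it has at most a simple pole, and its residue agrees on trigonometric polynomials with the orthogonal projection onto the $z$-eigenspace in $L^2_0$. The residue has finite rank, so the $z$-eigenspaces in $\cH$ and in $L^2_0$ coincide.

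Let $U_gu=zu$ with $u\in L^2_0$. The flip $\iota(x,y)=(y,x)$ satisfies $\iota g\iota=g^{-1}$, so $u\circ\iota$ is also an eigenfunction. Thus both $u$ and $u\circ\iota$ lie in $\cH$, which means that $u\in H^s$.

\textbf{Step 3. There are no such eigenfunctions.} Let $u_l$ and $v_l$ be the functions on $\T$ with Fourier coefficients $\hat u(\cdot,l)$ and $\hat u(-l,\cdot)$. By \eqref{e:blocks} we have $M_lu_l=zv_l$. For large $|l|$, \eqref{e:irregular} gives
$$\|u_l\|_2=\|v_l\|_2\le\tfrac12\|u_l\|_2+\|(1-\Pi_l)u_l\|_2+\|(1-\Pi_l)v_l\|_2 .$$
Let $\Sigma(N)$ be the sum of $|\hat u(k,l)|^2$ over $\max(|k|,|l|)>N$. Squaring and summing over $|l|>N$, we obtain $\Sigma(N)\le32\,\Sigma(N^q)$ for all large $N$. Since $u\in H^s$, it follows that
$$\Sigma(N)\le32^j\,\Sigma(N^{q^j})\le C\,32^jN^{-2sq^j}\to0\qquad(j\to\infty).$$
So $u$ is a trigonometric polynomial.

Suppose that $u_l\ne0$ for some $l\ne0$. Then $e(l\psi)=zv_l/u_l$ is a rational function of $e(y)$ without poles on the circle, so $\psi$ is Lipschitz. This implies $\|(1-\Pi_j)e(j\psi)\|_2\le C|j|^{1-q}\to0$ as $j\to\infty$, which contradicts \eqref{e:irregular} applied to the constant function. Hence $u_l=v_l=0$ for all $l\ne0$, and $u=0$.

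The spectral radius of $U_g$ on $\cH$ is therefore less than $1$. For $u,v\in C^\beta$ with mean zero we get
$$|\langle u,v\circ g^t\rangle|\le C\|u\|_{H^s}\|U_g^tv\|_\cH\le C\theta^t\|u\|_{C^\beta}\|v\|_{C^\beta}$$
with some $\theta<1$.
\end{proof}

\end{document}
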